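\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Exterior Serrin domains of arbitrary genus]{Exterior domains of arbitrary genus for Serrin's overdetermined problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive bounded solutions of $\Delta u+f(u)=0$ outside a compact subset of $\R^N$, with zero Dirichlet data and constant Neumann data. Berestycki, Caffarelli and Nirenberg conjectured that the compact set, if connected, is a ball. The known counterexamples are perturbations of a ball, and they leave open whether the conclusion survives at the level of topology. We show that it does not. In the plane there can be any finite number of holes. In $\R^3$, every closed orientable surface, connected or not, is diffeomorphic to the boundary of such a domain. The boundaries are real analytic, the solutions converge at infinity, and the single nonlinearity $f(u)=u-1$ serves for all of the examples.

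The construction starts from a radial solution that touches zero along a sphere. A small perturbation opens part of this sphere into a thin hole, whose shape is governed by a Signorini problem and can be prescribed.
\end{abstract}
\maketitle

\section{Introduction}

We study the overdetermined boundary value problem
\begin{equation}\label{serrin}
\left\{\begin{aligned}
\Delta u+f(u)&=0, & u&>0 &&\text{in }\Omega,\\
u&=0, & |\nabla u|&=c &&\text{on }\p\Omega.
\end{aligned}\right.
\end{equation}
Here $f$ is a Lipschitz function, $c\ge0$ is a constant, and the smooth domain $\Omega\subset\R^N$, $N\ge2$, is one of the unknowns. When $N=2$, the function $u$ is the stream function of a steady ideal flow whose free boundary $\p\Omega$ is at constant pressure.

Serrin \cite{Se} proved that a bounded domain on which \eqref{serrin} is solvable is a ball. For unbounded domains, Berestycki, Caffarelli and Nirenberg \cite{BCN} conjectured the following: if $u$ is bounded and $\R^N\setminus\overline\Omega$ is connected, then $\Omega$ is a half-space, a round cylinder, or the complement of a ball or of a round cylinder.

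Our concern is with \emph{exterior domains}, for which $K=\R^N\setminus\Omega$ is compact. Ros, Ruiz and Sicbaldi \cite{RRS2} showed that $K$ need not be round. Their sets $K$ are small deformations of a ball, however, and the topological question remained. Must $K$ be diffeomorphic to a ball? If not, which closed hypersurfaces occur as $\p\Omega$?

In this paper we answer the first question negatively in every dimension, and we answer the second completely in dimensions two and three.

\subsection{Main theorem}
Let $D\subset\R^{N-1}$ be the closure of a nonempty bounded open set with smooth boundary. It need not be connected. Choose a smooth function $\rho$ that is positive in $\inte D$, negative outside $D$, and has nonzero gradient on $\p D$. The \emph{thickening} of $D$ is
\[
T(D)=\{(x',x_N)\in\R^N: x_N^2\le\rho(x')\}.
\]
Up to a diffeomorphism of $\R^N$, it does not depend on $\rho$. It is a compact set with connected complement, and its boundary is a smooth hypersurface diffeomorphic to the double of $D$.

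\begin{theorem}\label{main}
Let $N\ge2$, let $f(u)=u-1$, and let $D$ be as above. There exists $c_0>0$ such that, for each $c\in[0,c_0)$, there is a compact set $K\subset\R^N$ with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item The boundary of $K$ is real analytic, and some diffeomorphism of $\R^N$ maps $T(D)$ onto $K$.
\item Problem \eqref{serrin} has a solution $u\in C^\infty(\overline\Omega)$ in $\Omega=\R^N\setminus K$, and
\begin{equation}\label{decay}
|u(x)-1|\le C(1+|x|)^{-\frac{N-1}2}.
\end{equation}
\end{enumerate}
\end{theorem}

Take for $D$ a union of intervals, a union of discs with holes, or a tubular neighborhood of a sphere. This gives the three parts of the next statement.

\begin{corollary}\label{cor}
Each of the following manifolds is diffeomorphic to the boundary of an exterior domain on which \eqref{serrin} has a bounded solution, with $f(u)=u-1$ and $c>0$:
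\begin{enumerate}[label=\rm(\alph*)]
\item for $N=2$, any finite disjoint union of circles;
\item for $N=3$, any closed orientable surface, connected or not;
\item for $N\ge3$, any product $\mathbb S^p\times\mathbb S^q$ with $p,q\ge1$ and $p+q=N-1$.
\end{enumerate}
\end{corollary}

A closed embedded hypersurface of $\R^N$ is orientable, so the lists in (a) and (b) are complete. The constant $c$ is the same on all boundary components. When $D$ is connected, so is $K$, and all hypotheses of the conjecture in \cite{BCN} hold. In $\R^3$ we therefore obtain counterexamples with compact boundary of every positive genus.

We point out two limits of the result. The holes are standardly embedded, and we do not know whether they can be knotted. Also, our solutions oscillate about their limit at the rate \eqref{decay}, so the theorem does not decide the analogous question for solutions in $H^1(\Omega)$.

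\subsection{History and comparison with earlier constructions}
The rigidity theory for exterior domains is due to Reichel \cite{Re}, Aftalion and Busca \cite{AB}, and Sirakov \cite{Si}. Using moving planes, they showed that $K$ is a single ball. They assumed that $u$ stays between its boundary value and its limit at infinity, and imposed a condition on $f$ near that limit. The conjecture in \cite{BCN} makes no such assumptions.

The first counterexample to the conjecture, a periodic perturbation of a cylinder, was found by Sicbaldi \cite{Sic}. Del Pino, Pacard and Wei \cite{dPW} then built solutions from large dilations of minimal and constant mean curvature surfaces. These domains can have complicated topology, but their boundaries are not compact. That approach cannot give compact boundaries of positive genus, since by Alexandrov's theorem there are no closed embedded surfaces to start from.

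The systematic study of the topology of domains supporting \eqref{serrin} was begun by Ros and Sicbaldi \cite{RS}. In the plane, Traizet \cite{Tr} classified the finitely connected examples for $f=0$, and Ros, Ruiz and Sicbaldi \cite{RRS1} proved the conjecture when $\p\Omega$ is connected and unbounded and $c\neq0$.

The closest earlier result is that of \cite{RRS2}. There $f(u)=u^p-u$, and the domains bifurcate from the complement of a ball. A local bifurcation of this kind preserves the diffeomorphism type. As far as we know, no exterior domain of any other type was known to support a positive solution of \eqref{serrin}, for any $f$.

We perturb instead from a hole of zero thickness, and several of the tools come from the theory of the obstacle problem. Thin coincidence sets over prescribed subsets of a hyperplane appear in Schaeffer's examples \cite{Sc}, where the obstacle may be chosen freely. The Signorini problem arises in the work of Figalli and Serra \cite{FS} as the second blow-up at a singular point. Obstacle problems for the Helmholtz operator were used to construct quadrature domains in \cite{KLSS}. Our regularity argument rests on Caffarelli's directional monotonicity method \cite{Ca2,PSU}. The general scheme of building a stable local model and approximating it by global solutions of a linear equation is familiar from the work of Enciso and Peralta-Salas \cite{EP} on level sets. The difficulty here is that such an approximation gives no control of the sign of the solution elsewhere, whereas \eqref{serrin} requires $u>0$ in all of $\Omega$.

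\subsection{Heuristic discussion}
Put $L=\Delta+1$, so that the equation reads $Lu=1$. It has an entire radial solution $U\ge0$ that vanishes exactly on a sphere $S$. Consider first $c=0$. Extending $u$ by zero, we then seek a nonnegative solution of the obstacle problem $Lu=\mathbf 1_{\{u>0\}}$.

Write $u=U+\eps v$. Away from $S$, positivity is automatic for small $\eps$, however large $v$ may be. Thus the sign of $v$ has to be controlled only on $S$, where we can prescribe it. The hole $K=\{u=0\}$ should be a layer of thickness $\eps m$ over a region $D\subset S$. Formally, $v$ then converges to a solution of the Signorini problem
\[
Lv_0=-m\,\sigma,\qquad v_0=0\ \text{ on } D,\qquad v_0>0\ \text{ on }S\setminus D,
\]
where $\sigma$ is surface measure. We choose $D$ first, construct $v_0$, and read off the incoming wave that produces it.

Convergence of $v$ to $v_0$ does not by itself determine the topology of $K$, which could have small extra handles or components. The main concern is the edge of $D$, where the curvature of $\p K$ becomes unbounded as $\eps\to0$. Here the rotational invariance of $U$ is decisive. If $X$ is a rotation field, then $Xv=\eps^{-1}Xu$ vanishes on $K$. Near the edge, and for $X$ pointing out of $D$, its limit $Xv_0$ dominates $|\nabla U|$. A maximum principle on balls of \emph{fixed} size converts this into $Xu\ge\eps|\nabla u|$. That inequality gives an open cone of monotonicity, and with it both regularity and the topological type.

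Finally we pass from $c=0$ to $c>0$. This is a singular perturbation, since the linearized operator is essentially $1+c|\nabla|$, but it has the favorable sign.

\subsection{Plan}
Section~\ref{sec:ref} introduces the radial solution and recasts the problem in terms of potentials. The profile $v_0$ is constructed in Section~\ref{sec:limit}. In Section~\ref{sec:K} we solve the obstacle problem and identify its coincidence set. Section~\ref{sec:proof} completes the proof of Theorem~\ref{main}, first for $c=0$ and then for $c>0$.

\subsection*{Notation}
We write $B_\delta(x)$ for an open ball, and $B_\delta=B_\delta(0)$. The symbols $\lesssim$ and $\gtrsim$ denote inequalities up to a constant independent of the small parameters. We set $h_\pm=\max(\pm h,0)$. All function spaces are real.

\section{Reformulation}\label{sec:ref}

In this section we fix the background solution and the ansatz. We also find a ball on which $L$ behaves like a coercive operator.

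\subsection{The radial solution}
Let $J(x)$ be the mean of $\cos(x\cdot\omega)$ over the unit sphere. It is a radial solution of $LJ=0$ that is positive on $\overline{B_1}$. Consequently, \emph{the maximum principle for $L$ holds in every open subset of a unit ball}.

As a function of $r=|x|$, the derivative $J'$ is a negative multiple of $r^{1-N/2}J_{N/2}(r)$, where $J_\nu$ is the Bessel function. Let $R$ be its first positive zero. Then $J$ decreases on $[0,R]$, and $J(R)=-J''(R)<0$. In particular $R>\pi/2$. Since $J^2+(J')^2$ is strictly decreasing, $|J(r)|<|J(R)|$ for $r>R$. Therefore
\[
U=1-J/J(R)
\]
solves $LU=1$, satisfies \eqref{decay}, and is positive except on $S=\p B_R$.

We use the coordinates $\theta=Rx/|x|\in S$ and $d=|x|-R$. In them,
\begin{equation}\label{U}
U=\tfrac12d^2+O(d^3),\qquad U'=d+O(d^2),\qquad U\gtrsim\min(d^2,1).
\end{equation}

By a \emph{wave} we mean a finite linear combination of the functions
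\[
r^{1-N/2}J_{N/2-1+\ell}(r)\,Y(\theta),
\]
where $Y$ is a spherical harmonic of degree $\ell$. Waves solve $L\psi=0$ in $\R^N$ and are $O(r^{-(N-1)/2})$ at infinity. The radial factor vanishes at $r=R$ only when $\ell=1$, because $J(R)\ne0$ and the first zero of $J_\nu$ increases with $\nu$. Thus the Dirichlet kernel of $L$ in $B_R$ consists of the waves of degree one.

A \emph{rotation field} is a vector field $X=Ax\cdot\nabla$ with $A$ antisymmetric. Such fields commute with $L$, and they annihilate $U$ and $d$.

\subsection{Potentials}
Let $\Phi$ be the real part of the outgoing fundamental solution of $-L$. It is radial, smooth away from the origin, and $O(r^{-(N-1)/2})$ at infinity. At the origin it has the usual positive Newtonian or logarithmic singularity. Every compactly supported distribution $w$ satisfies
\begin{equation}\label{rep}
w=-\Phi*Lw.
\end{equation}
For compactly supported $\mu\in H^{-1}(\R^N)$ we have $\Phi*\mu\in H^1_{\rm loc}$, and we set
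\[
Q(\mu)=\langle\Phi*\mu,\mu\rangle.
\]

\begin{lemma}\label{coercive}
If $B$ is a closed ball of sufficiently small radius, then $Q(\mu)\gtrsim\|\mu\|_{H^{-1}}^2$ for all $\mu\in H^{-1}(\R^N)$ supported in $B$.
\end{lemma}

\begin{proof}
We may suppose that $B\subset B_{1/2}$ is centered at the origin. In $B_1$ write $\Phi*\mu=w_1+w_2$, where $w_1\in H^1_0(B_1)$, $-Lw_1=\mu$ and $Lw_2=0$. The first Dirichlet eigenvalue of $B_1$ exceeds $1$, so
\[
\langle w_1,\mu\rangle\gtrsim\|w_1\|_{H^1}^2\gtrsim\|\mu\|_{H^{-1}}^2.
\]
Interior estimates give $\|w_2\|_{C^1(B_{1/2})}\lesssim\|\mu\|_{H^{-1}}$. Hence, if $\chi\in C_c^\infty(B_{1/2})$ equals $1$ near $B$,
\[
|\langle w_2,\mu\rangle|=|\langle\chi w_2,\mu\rangle|\lesssim\|\chi\|_{H^1}\|\mu\|_{H^{-1}}^2.
\]
None of these constants depends on $B$. Points have zero capacity when $N\ge2$, so $\|\chi\|_{H^1}$ can be made arbitrarily small by shrinking $B$.
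\end{proof}

We fix such a ball $B$, of radius less than $\frac12$ and centered on $S$. By a dilation followed by inverse stereographic projection, \emph{we identify $D$ with a subset of $S\cap\inte B$}. Its interior $\inte D$ and its boundary $\Gamma$ are taken relative to $S$.

\subsection{The perturbed problem}
For $c=0$ we look for a solution of the form
\begin{equation}\label{ansatz}
U+\eps(\psi+\Phi*\mu),
\end{equation}
where $\psi$ is a wave and $\mu$ is a bounded function supported in $B$. Any such function is $C^1$ and satisfies \eqref{decay}. Suppose that it is nonnegative, and that $\mu=0$ wherever it is positive. Then it solves $Lu=1$ off its zero set, and its gradient vanishes on that set. Our task is to achieve this with a smooth zero set of the required type.

\section{The limiting profile and its approximation}\label{sec:limit}

We now construct $v_0$, beginning near the edge $\Gamma$. For $\theta\in S$ near $\Gamma$, let $y\in\Gamma$ be the nearest point and let $s$ be the signed geodesic distance to $\Gamma$, negative in $\inte D$. When $N=2$, the variable $y$ ranges over a finite set. We use $(y,s,d)$ as coordinates and put
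\[
\zeta=s+\mathrm id=|\zeta|e^{\mathrm i\vartheta},\qquad|\vartheta|\le\pi.
\]
The two sides of $D$ correspond to $\vartheta=\pm\pi$.

For an integer $n$, let $\cH_n$ be the space of finite sums
\[
\re\sum_{b\ge0}c_b(y)\,\zeta^{\,n+\frac12-b}\,\bar\zeta^{\,b},
\]
where $b$ is an integer and the $c_b$ are smooth complex functions on $\Gamma$. Each element is $|\zeta|^{n+1/2}$ times a smooth function on $\Gamma\times[-\pi,\pi]$. Expansions of this kind are standard at the edge of a slit; compare \cite{DS}.

\begin{lemma}\label{edge}
Let $M\ge2$. There is a function $V=V_1+\dots+V_M$, with $V_1=\re\zeta^{3/2}$ and $V_n\in\cH_n$, such that every $V_n$ vanishes at $\vartheta=\pm\pi$ and
\[
|\nabla^iLV|\lesssim|\zeta|^{M-\frac12-i}\qquad\text{off $D$, near $\Gamma$, for each } i\ge0.
\]
\end{lemma}

\begin{proof}
We have
\[
\Delta=\p_d^2+\frac{N-1}{R+d}\,\p_d+\frac{R^2}{(R+d)^2}\,\Delta_S.
\]
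Hence $L=\p_s^2+\p_d^2+L'$, where $L'$ is a combination, with smooth coefficients, of $d\,\p_s^2$, $\p_s$, $\p_d$, and differential operators in $y$ alone.

The derivatives $\p_s,\p_d$ map $\cH_n$ to $\cH_{n-1}$, and multiplication by $s$ or $d$ maps it to $\cH_{n+1}$. Expand the coefficients of $L'$ by Taylor's formula in $(s,d)$. For $g\in\cH_n$, we find that $L'g$ is a sum of elements of $\cH_i$, $n-1\le i\le M-2$, and of a remainder obeying the stated bounds. By induction, it therefore suffices to solve
\[
(\p_s^2+\p_d^2)V_n=g\in\cH_{n-2},\qquad V_n\in\cH_n,\qquad V_n|_{\vartheta=\pm\pi}=0.
\]

The equation is solved term by term, using
\[
(\p_s^2+\p_d^2)\,\zeta^{a+1}\bar\zeta^{\,b+1}=4(a+1)(b+1)\,\zeta^a\bar\zeta^{\,b}.
\]
The factor is nonzero because $a\in\frac12+\mathbb Z$ and $b\ge0$. At $\vartheta=\pm\pi$, every monomial $\zeta^{n+1/2-b}\bar\zeta^{\,b}$ equals $\pm\mathrm i(-1)^n|\zeta|^{n+1/2}$. The traces of the solution are therefore $\pm\beta(y)|\zeta|^{n+1/2}$ for a single real function $\beta$. We remove both by subtracting $(-1)^n\beta(y)\im\zeta^{n+1/2}$, which is harmonic in $(s,d)$ and belongs to $\cH_n$.
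\end{proof}

For $x_0\in\Gamma$, let $\mathcal R(x_0)$ be the compact set of rotation fields $X=Ax\cdot\nabla$ such that $A$ has operator norm at most $1$ and $(Xs)(x_0)\ge\frac12$.

\begin{proposition}\label{profile}
There exist $\phi_0\in C^3_c(\R^N)$ and $m\in C(S)$, with $m>0$ in $\inte D$ and $m=0$ elsewhere, such that
\[
v_0=\phi_0+\Phi*\mu_0,\qquad\mu_0=m\,\sigma,
\]
is bounded and locally Lipschitz, and the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item $v_0=0$ on $D$ and $v_0>0$ on $S\setminus D$.
\item There is a continuous function $t$ on $\inte D$ such that
\[
v_0(\theta,d)=-t(\theta)d-\tfrac12m(\theta)|d|+o(d)\qquad\text{as }d\to0,
\]
locally uniformly for $\theta\in\inte D$.
\item Each $x_0\in\Gamma$ has a neighborhood in which $Xv_0\ge3|d|$ for all $X\in\mathcal R(x_0)$.
\item There are waves $\psi_j$ converging to $\phi_0$ in $C^3(\overline{B_R})$.
\end{enumerate}
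\end{proposition}

\begin{proof}
Take $V$ from Lemma~\ref{edge}, with $M=N+5$. On $S$ we have
\[
V=s^{3/2}(1+O(s))\quad(s>0),\qquad
\p_dV|_{d=0^\pm}=\mp\tfrac32|s|^{1/2}(1+O(s))\quad(s<0).
\]
Choose a smooth function $0\le\chi\le1$ on $S$ that equals $1$ near $\Gamma$ and is supported where these factors $1+O(s)$ are positive. Let $\tilde\chi(d)$ be a cutoff with small support that equals $1$ near $0$, and set
\[
W=\tilde\chi(d)\Big(\chi V+(1-\chi)\big(\mathbf 1_{S\setminus D}(\theta)-|d|\,\mathbf 1_D(\theta)\big)\Big).
\]
Then $W$ is Lipschitz and compactly supported. It vanishes on $D$ and is positive on $S\setminus D$. Let $-m$ be the jump of $\p_dW$ across $S$. This $m$ has the stated properties.

Since $\nabla W$ is bounded and $\Gamma$ has codimension two,
\[
LW=-m\,\sigma+E,
\]
where $E$ is the pointwise value of $LW$ off $S$. By Lemma~\ref{edge}, $E$ is $C^{M-1}$ up to $S$ from each side. Rotations preserve both sides, so $X_1\cdots X_iE\in L^\infty$ for any $i\le M-1$ rotation fields. By \eqref{rep},
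\[
W=\phi_*+\Phi*\mu_0,\qquad\phi_*=-\Phi*E.
\]
Rotation fields commute with convolution by $\Phi$. Hence $X_1\cdots X_i\phi_*\in C^1(\R^N)$ for $0\le i\le M-1$, and in particular $\phi_*|_S\in C^{M-1}(S)$.

Next we remove the harmonics of degree one. The moments $\int_S b\,\theta\,d\sigma$ of nonnegative functions $b\in C_c^\infty(S\setminus B)$ form a convex cone. Choose an orthonormal basis in which the center of $B$ lies on the diagonal. Bumps centered at $\pm Re_i$ show that the cone contains every $\pm e_i$, so it is all of $\R^N$. We can thus choose $b$ so that $g=\phi_*|_S+b$ has no component of degree one.

The partial sums $g_j$ of the spherical harmonic expansion of $g$ converge in $H^{M-1}(S)$, and hence in $C^4(S)$. Let $\psi_j$ be the wave that equals $g_j$ on $S$ and has no component of degree one. These waves are orthogonal to the Dirichlet kernel of $L$ in $B_R$. By the Fredholm alternative and Schauder estimates, they converge in $C^3(\overline{B_R})$. Let $\phi_0\in C_c^3(\R^N)$ be any extension of the limit. This proves (d).

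We now have $v_0=W+e$, where $e=\phi_0-\phi_*$ is bounded. On $S$ this reads $v_0=W+b$, which gives (a). The functions $e$ and $Xe$ are $C^1$, and they vanish on $S$ near $D$. This gives (b), because $W$ is smooth up to $\inte D$ from each side. It also shows that $Xe=O(|d|)$ near $\Gamma$.

For (c), note that $X$ is the sum of $(Xs)\p_s$ and a derivative in $y$, and that $Xs\ge\frac13$ near $x_0$. The term $V_1$ does not depend on $y$, and
\[
\p_sV_1=\tfrac32|\zeta|^{1/2}\cos(\vartheta/2).
\]
For $n\ge2$, the derivatives of $V_n$ in $s$ and $y$ vanish at $\vartheta=\pm\pi$, so they are $O(|\zeta|^{3/2}\cos(\vartheta/2))$. Finally, $|d|\le2|\zeta|\cos(\vartheta/2)$. Altogether,
\[
Xv_0\ge\big(\tfrac12-C|\zeta|^{1/2}\big)|\zeta|^{1/2}\cos(\vartheta/2)\ge3|d|
\]
near $x_0$, uniformly for $X\in\mathcal R(x_0)$.
\end{proof}

The waves $\psi_j$ may be very large just outside $B_R$, so we temporarily modify them there. Choose $\tau_j\in(0,1)$ so small that
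\[
\|\psi_j-\phi_0\|_{C^3(\overline{B_{R+\tau_j}})}\to0.
\]
Extending these differences with uniformly bounded extension operators, we obtain $\phi_j\in C_c^3(\R^N)$ with
\begin{equation}\label{phij}
\phi_j=\psi_j\ \text{ in }B_{R+\tau_j},\qquad\phi_j\to\phi_0\ \text{ in }C^3(\R^N).
\end{equation}
The errors $F_j=L\phi_j$ and $F_0=L\phi_0$ satisfy
\begin{equation}\label{F}
F_j=0\ \text{ in }B_{R+\tau_j},\qquad F_j\to F_0\ \text{ in }C^1(\R^N),\qquad\nabla F_0=0\ \text{ on }S.
\end{equation}
Lastly, we choose $\eps_j\in(0,1/j)$ such that
\begin{equation}\label{epsj}
\eps_j\big(j+\sup|\psi_j|\big)<\inf_{|x|\ge R+\tau_j}U.
\end{equation}

\section{Properties of the coincidence set}\label{sec:K}

With the profile in hand, we turn to the obstacle problem. We drop the index $j$ from $\eps,\tau,\phi,\psi$ and $F$. All limits in this section are as $j\to\infty$, and all assertions are for large $j$.

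\subsection{Existence and convergence}
Let $\mu$ minimize
\[
I(\mu)=\tfrac12Q(\mu)+\int(\eps^{-1}U+\phi)\,\mu\,dx
\]
among measurable functions with $0\le\mu\le\eps^{-1}$ that vanish outside $B$. A minimizer exists because $I$ is convex and continuous on $L^2(B)$. Define
\[
v=\phi+\Phi*\mu,\qquad u=U+\eps v.
\]
Both functions belong to $W^{2,q}_{\rm loc}$ for every finite $q$, and so are $C^1$. They satisfy $Lv=F-\mu$ and $Lu=1+\eps F-\eps\mu$. Minimality gives $\int u(\mu'-\mu)\ge0$ for every admissible $\mu'$. Thus
\begin{equation}\label{EL}
\mu=0\ \text{ a.e. in }\{u>0\},\qquad\mu=\eps^{-1}\ \text{ a.e. in }B\cap\{u<0\}.
\end{equation}

\begin{lemma}\label{conv}
We have $v\to v_0$ in $H^1_{\rm loc}$ and uniformly on $\R^N$. Moreover $u\ge0$. The set $K=\{u=0\}$ is a compact subset of $B_{R+\tau}$, and it eventually lies in any given neighborhood of $D$.
\end{lemma}

\begin{proof}
For every admissible $\mu'$,
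\begin{equation}\label{square}
I(\mu')+\tfrac12Q(\mu_0)=\tfrac12Q(\mu'-\mu_0)+\int\big(\eps^{-1}U+v_0+\phi-\phi_0\big)\mu'\,dx.
\end{equation}
Take $\mu'=\eps^{-1}\mathbf 1_{\{0<d<\eps m(\theta)\}}$. Its mass is bounded, and $\eps^{-1}U+|v_0|\lesssim\eps$ on its support. Integration along radial lines gives $\|\mu'-\mu_0\|_{H^{-1}}\lesssim\eps^{1/2}$. For this choice, the right side of \eqref{square} tends to zero.

On the other hand, $v_0\ge-C|d|$ in $B$, so \eqref{U} gives $\eps^{-1}U+v_0\ge-C\eps$ there. Also $\int\mu\lesssim\|\mu\|_{H^{-1}}$. Applying \eqref{square} to the minimizer and using Lemma~\ref{coercive}, we obtain
\[
\|\mu-\mu_0\|_{H^{-1}}^2\le o(1)\big(1+\|\mu-\mu_0\|_{H^{-1}}\big).
\]
Hence $\mu\to\mu_0$ in $H^{-1}$, and $v\to v_0$ in $H^1_{\rm loc}$.

For small $\delta$, split $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is smooth and $\Phi_2$ is supported in $B_\delta$, with $0\le\Phi_2\le\Phi$ there. Then, uniformly on $\R^N$,
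\[
\Phi*\mu\ge\Phi_1*\mu=\Phi_1*\mu_0+o(1)\ge\Phi*\mu_0-C\delta|\log\delta|+o(1).
\]
Since $\delta$ is arbitrary, $v\ge v_0-o(1)$ uniformly.

Let $\mathcal O$ be an open neighborhood of $D$. Near the compact set $S\setminus\mathcal O$ the function $v_0$ has a positive lower bound, and away from $S$ so does $U$. Therefore $u>0$ outside $\mathcal O$. By \eqref{epsj}, we also have $u>0$ outside $B_{R+\tau}$. It follows that the open set $\{u<0\}$ lies in $B\cap B_{R+\tau}$, and $Lu=0$ in it by \eqref{F} and \eqref{EL}. The maximum principle shows that this set is empty.

It remains to bound $v$ from above. The support of $\mu-\mu_0$ shrinks to $D$, so $v\to v_0$ uniformly outside the $\delta$-neighborhood of $D$. Where $v>0$ we have $u>0$ and $Lv=F$. Thus $Lv_+\ge-C$ weakly. For $x\in D$, the local maximum principle gives
\[
\sup_{B_\delta(x)}v_+\lesssim\delta^{-N/2}\|v_+\|_{L^2(B_{2\delta}(x))}+\delta^2\lesssim\delta+o(1),
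\]
because $|v_0|\lesssim\delta$ in $B_{2\delta}(x)$. This is uniform in $x$, and $\delta$ is arbitrary.
\end{proof}

We record that
\begin{equation}\label{eqs}
u=|\nabla u|=0\ \text{ on }K,\qquad Lv=F\ \text{ and }\ Lu=1+\eps F\ \text{ off }K.
\end{equation}
Both $u$ and $v$ are $C^3$ off $K$.

\subsection{A layer inside the coincidence set}
The next lemma rules out perforations over the interior of $D$.

\begin{lemma}\label{layer}
For each compact set $D'\subset\inte D$ there are $\beta>0$ and $\tilde t\in C^\infty(S)$, independent of $j$, such that
\[
\{(\theta,d):\theta\in D',\ |d-\eps\tilde t(\theta)|\le\eps\beta\}\subset K.
\]
\end{lemma}

\begin{proof}
Choose $\beta$ and $\tilde t$ so that $m\ge12\beta$ and $|\tilde t-t|\le\beta$ on a compact neighborhood of $D'$ in $\inte D$. Let $\theta_0\in D'$ and $|\lambda-\tilde t(\theta_0)|\le\beta$. All estimates below are uniform in $\theta_0$ and $\lambda$. By Proposition~\ref{profile}(b), for small $\delta$,
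\[
v_0\le-\lambda d-2\beta|d|\qquad\text{in }\overline{B_\delta(\theta_0)}.
\]

Regard $U$ as a function of $r$, and consider the nonnegative barrier
\[
\bar u=(1-C_0\eps)\,U(r-\eps\lambda)+\eps|\theta-\theta_0|^2.
\]
We have $L[U(r-\eps\lambda)]=1+O(\eps)$. We can therefore fix $C_0$, independently of $\delta$ and $j$, so that $L\bar u\le1+\eps F$ in $B_\delta(\theta_0)$. After decreasing $\delta$, \eqref{U} gives
\[
\eps^{-1}(\bar u-U)\longrightarrow|\theta-\theta_0|^2-\lambda U'-C_0U\ \ge\ v_0+|\theta-\theta_0|^2+\beta|d|,
\]
with uniform convergence on the closed ball. The sum of the last two terms has a positive lower bound on $\p B_\delta(\theta_0)$. By Lemma~\ref{conv}, $u<\bar u$ on that sphere.

In $B_\delta(\theta_0)\cap\{u>\bar u\}$ we have $u>0$, and hence $L(u-\bar u)\ge0$. This set is empty by the maximum principle. Since $\bar u$ vanishes at $(\theta_0,\eps\lambda)$, so does $u$.
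\end{proof}

\subsection{Directional monotonicity}
We use the following version of Caffarelli's positivity lemma; compare \cite{Ca2} and \cite[Chapter 4]{PSU}.

\begin{lemma}\label{positive}
For each $\delta\in(0,1)$ there is $\kappa>0$ with the following property. Let $h$ be continuous in $B_\delta$, and suppose that $h$ is $C^2$ and $Lh\le-\frac12$ in $\{h<0\}$. If $\|h_-\|_{L^2(B_\delta)}\le\kappa$, then $h\ge0$ in $B_{\delta/4}$.
\end{lemma}

\begin{proof}
The function $h_-$ satisfies $Lh_-\ge0$ in the sense of distributions. For small $\kappa$, the local maximum principle gives $h_-\le\delta^2/(128N)$ in $B_{\delta/2}$. In particular, $\Delta h\le-\frac14$ in $B_{\delta/2}\cap\{h<0\}$.

Suppose that $h(x_1)<0$ for some $x_1\in B_{\delta/4}$. Then $h+|x-x_1|^2/(8N)$ is superharmonic in $B_{\delta/4}(x_1)\cap\{h<0\}$ and nonnegative on the boundary of this set. It is negative at $x_1$, which is impossible.
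\end{proof}

\begin{proposition}\label{mono}
There are constants $0<\eta'\le\eta$, independent of $j$, such that
\begin{equation}\label{mono1}
\p_su\ge\eps(|\nabla u|+u)\qquad\text{for }|s|\le3\eta,\ |d|\le3\eta,
\end{equation}
and
\begin{equation}\label{mono2}
z\,\p_du\ge\tfrac14|z|(|\nabla u|+u)\qquad\text{for }\theta\in D,\ \dist(\theta,\Gamma)\ge\eta,\ |d|\le\eta'.
\end{equation}
Here distance is measured in $S$, and $z=d-\eps\tilde t(\theta)$, with $\tilde t$ given by Lemma~\ref{layer} for
\[
D'=\{\theta\in D:\dist(\theta,\Gamma)\ge\eta/2\}.
\]
\end{proposition}

\begin{proof}
Let $x_0\in\Gamma$, let $X\in\mathcal R(x_0)$, and let $e$ be a unit vector. Consider
\[
h=Xv-\p_eu-u.
\]
Because $XU=0$, we have $Xv=\eps^{-1}Xu$. So the continuous function $h$ vanishes on $K$. Off $K$, by \eqref{eqs} and \eqref{F},
\[
Lh=XF-\eps\p_eF-1-\eps F\le-\tfrac12
\]
in a ball $B_\delta(x_0)$ with $\delta$ independent of $j$.

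By Lemma~\ref{conv}, $h$ converges in $L^2(B_\delta(x_0))$ to $Xv_0-\p_eU-U$, uniformly in $X$ and $e$. For small $\delta$ this limit is nonnegative, by Proposition~\ref{profile}(c) and \eqref{U}. Lemma~\ref{positive} therefore applies for all $X$ and $e$ at once, and yields
\[
Xu\ge\eps(|\nabla u|+u)\qquad\text{in }B_{\delta/4}(x_0),\quad X\in\mathcal R(x_0).
\]
At any point near $x_0$, the vector $\p_s$ is the value of some field in $\mathcal R(x_0)$. Since $\Gamma$ is compact, \eqref{mono1} follows.

Now let $x_0\in D$ with $\dist(x_0,\Gamma)\ge\eta$, and put $e_0=x_0/R$. Take $\delta$ so small that $\theta\in D'$ throughout $B_\delta(x_0)$. For either sign, consider
\[
h=\mathbf 1_{\{\pm z>0\}}\big(\pm2\p_{e_0}u-\p_eu-u\big).
\]
This function is continuous in $B_\delta(x_0)$, since the surface $z=0$ lies in $K$ by Lemma~\ref{layer}. In $\{h<0\}$ we have $Lh=-1+O(\eps)$. The $L^2$ limit of $h$ is
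\[
\mathbf 1_{\{\pm d>0\}}\big(\pm2\p_{e_0}U-\p_eU-U\big),
\]
which is nonnegative for small $\delta$ by \eqref{U}. Lemma~\ref{positive} gives
\[
\pm2\p_{e_0}u\ge|\nabla u|+u\qquad\text{in }B_{\delta/4}(x_0)\cap\{\pm z>0\}.
\]
We may assume that $|x/|x|-e_0|\le\frac14$ in this ball. Then $\pm\p_du\ge\frac14(|\nabla u|+u)$ on the same set, and \eqref{mono2} follows by compactness.
\end{proof}

\subsection{Regularity and topology}
We need two classical results.
\begin{enumerate}[label=\rm(\Alph*)]
\item (Caffarelli \cite{Ca1,Ca2}.) Let $u\ge0$ solve $\Delta u=g\,\mathbf 1_{\{u>0\}}$, with $g$ positive and $C^{1}$. If $\{u=0\}$ has positive density at a free boundary point, then near that point the free boundary is a $C^1$ hypersurface and $u$ is $C^2$ up to it.
\item (Kinderlehrer and Nirenberg \cite{KN}.) Let $u$ solve $Lu=1$ on one side of a $C^1$ hypersurface and be $C^2$ up to it. If $u=0$ and $|\nabla u|=c$ on the hypersurface, for a constant $c\ge0$, then the hypersurface is real analytic.
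\end{enumerate}

\begin{proposition}\label{topology}
The set $K$ is a compact domain with real-analytic boundary, possibly disconnected. Some diffeomorphism of $\R^N$ maps $T(D)$ onto $K$.
\end{proposition}

\begin{proof}
Let $\rho\in C^\infty(S)$ equal $\eta-s$ for $|s|\le2\eta$, be positive in the rest of $D$, and be negative in the rest of $S$. Fix $a>0$ so small that
\[
K_*=\{(\theta,d):d^2\le a\rho(\theta)\}
\]
lies in $\{|d|<\eta'\}$. In the stereographic chart times the $d$-axis, $K_*$ is the thickening of $D$ with a collar attached. Since an embedding of a closed ball extends to a diffeomorphism of $\R^N$, some diffeomorphism of $\R^N$ maps $T(D)$ onto $K_*$. Moreover $K_*$ is a fixed neighborhood of $D$, so $K\subset\inte K_*$.

Let $0\le\alpha(\theta)\le1$ be smooth, equal to $1$ for $-\eta\le s\le3\eta$, and equal to $0$ at the points of $D$ with $\dist(\theta,\Gamma)\ge2\eta$. Near $K_*$ define the smooth vector field
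\[
Y=\alpha\,\p_s+(1-\alpha)z\,\p_d.
\]
Proposition~\ref{mono} gives
\begin{equation}\label{Y}
Yu\ge\gamma(|\nabla u|+u),\qquad\gamma=\eps\alpha+\tfrac14(1-\alpha)|z|.
\end{equation}
Both $Y$ and $\gamma$ vanish only on $\{\alpha=z=0\}$, and this set lies in $\inte K$ by Lemma~\ref{layer}.

Let $x_1\in\p K$. By \eqref{Y} and continuity, $\p_eu\ge0$ near $x_1$ for all vectors $e$ in an open cone about $Y(x_1)$. Hence $K$ is a Lipschitz subgraph near $x_1$, and it has positive density there. Near $K$ we have $F=0$ and $\Delta u=(1-u)\mathbf 1_{\{u>0\}}$. Results (A) and (B) show that $\p K$ is real analytic. The cone condition also shows that $Y$ is transverse to $\p K$ and points out of $K$.

The field $Y$ also points strictly out of $K_*$. Indeed, on $\p K_*$,
\[
Y(d^2-a\rho)=a\alpha+2(1-\alpha)zd.
\]
Where $\alpha<1$ on $\p K_*$, the quantity $|d|$ has a positive lower bound independent of $j$, so $zd>0$.

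Finally, on the compact set $K_*\setminus\inte K$ we have $Yu\ge\gamma_0u$ for some $\gamma_0>0$. A forward orbit in this set cannot return to $K$, and $u$ grows exponentially along it. It therefore reaches $\p K_*$ in finite time. A backward orbit cannot leave through $\p K_*$, and $u$ decays exponentially along it. It therefore enters a flow collar of $\p K$ and reaches $\p K$ in finite time.

Thus the flow identifies $K_*\setminus\inte K$ with $\p K\times[0,1]$. Sliding along the orbits gives a diffeomorphism of $\R^N$ that maps $K_*$ onto $K$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We now fix $j$ large. It remains to undo the modification \eqref{phij}, and then to raise the Neumann constant.

\subsection{Zero Neumann data}\label{sec:zero}
Set
\[
u_*=U+\eps(\psi+\Phi*\mu).
\]
This is of the form \eqref{ansatz}, and it equals $u$ in $B_{R+\tau}$. The potentials $\Phi*\mu=v-\phi$ are bounded independently of $j$. So \eqref{epsj} shows that $u_*>0$ outside $B_{R+\tau}$.

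Hence $u_*$ solves \eqref{serrin} in $\Omega=\R^N\setminus K$ with $c=0$, and it satisfies \eqref{decay}. It is smooth up to the analytic hypersurface $\Sigma=\p K$. We may assume that $K\subset\inte B$.

\subsection{The exterior Dirichlet problem}
For an integer $k\ge N+3$, let $g$ range over the functions in $H^{k-2}(\R^N)$ supported in $B$, and define
\[
\mathcal X^k=\{(\Phi*g)|_\Omega\},\qquad\mathcal Y^k=\{g|_\Omega\}.
\]
We give $\mathcal Y^k$ the norm of $H^{k-2}(\Omega)$. We give $\mathcal X^k$ the norm of $H^k(\Omega\cap B')$, where $B'$ is the unit ball concentric with $B$.

By \eqref{rep}, a function $p$ that is locally $H^k$ up to $\Sigma$ belongs to $\mathcal X^k$ exactly when it agrees outside $B$ with the potential of a distribution supported in $B$. In that case any $H^k_{\rm loc}$ extension $\tilde p$ to $\R^N$ satisfies $\tilde p=-\Phi*L\tilde p$. It follows that $\mathcal X^k$ is complete, and that
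\begin{equation}\label{Xdecay}
|p(x)|\lesssim\|p\|_{\mathcal X^k}(1+|x|)^{-\frac{N-1}2}.
\end{equation}
Put $w=U+\eps\psi$. This is an entire solution of $Lw=1$, and $u_*-w\in\mathcal X^k$ for every $k$.

\begin{lemma}\label{iso}
The map $p\mapsto(Lp,p|_\Sigma)$ is an isomorphism from $\mathcal X^k$ onto $\mathcal Y^k\times H^{k-1/2}(\Sigma)$.
\end{lemma}

\begin{proof}
Suppose that $p$ is in the kernel. By \eqref{rep}, its extension by zero equals $\Phi*\varsigma$, where $\varsigma$ is a single layer on $\Sigma$. Then $Q(\varsigma)=0$, because the potential vanishes on $\Sigma$. Lemma~\ref{coercive} gives $\varsigma=0$, so $p=0$.

For surjectivity, we subtract a potential and reduce to the case $Lp=0$. By Lemma~\ref{coercive}, the form $Q$ is coercive on single layers with density in $H^{-1/2}(\Sigma)$. The Lax--Milgram theorem provides a single layer potential with the prescribed trace. By elliptic regularity, its restriction to $\Omega$ belongs to $\mathcal X^k$.
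\end{proof}

Let $\nu$ be the unit normal to $\Sigma$ pointing into $\Omega$. Fix a linear operator $\mathcal E$, bounded from $H^{k-1/2}(\Sigma)$ to $H^k(\R^N;\R^N)$ for every $k$, such that $\mathcal Eh=h\nu$ on $\Sigma$ and $\mathcal Eh$ is supported in a fixed compact subset of $\inte B$. For small $h$, the map $\Psi_h=\mathrm{id}+\mathcal Eh$ is a diffeomorphism. Write $\Omega_h$ and $\Sigma_h$ for the images of $\Omega$ and $\Sigma$. Let $\nu_h$ be the corresponding normal, and let $H_h=\operatorname{div}_{\Sigma_h}\nu_h$. Functions on $\Sigma_h$ are identified with functions on $\Sigma$ through $\Psi_h$.

Since $H^{k-2}$ is an algebra, the pullback of $L$ by $\Psi_h$ is a bounded operator $\mathcal X^k\to\mathcal Y^k$ depending smoothly on $h$. By Lemma~\ref{iso}, for each $g\in H^{k-1/2}(\Sigma)$ there is a unique function $P_hg$ with
\[
LP_hg=0\ \text{ in }\Omega_h,\qquad P_hg=g\ \text{ on }\Sigma_h,\qquad(P_hg)\circ\Psi_h\in\mathcal X^k.
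\]
Its pullback depends smoothly on $h$. Define
\[
\Lambda_hg=-\p_{\nu_h}P_hg,\qquad u_h=w-P_h(w|_{\Sigma_h}),\qquad\cN(h)=\p_{\nu_h}u_h.
\]
Then $Lu_h=1$ in $\Omega_h$ and $u_h=0$ on $\Sigma_h$. For every $k$, the map $\cN$ is smooth from a neighborhood of $0$ in $H^{k-1/2}(\Sigma)$ to $H^{k-3/2}(\Sigma)$. At $h=0$ we recover $u_*$, so $\cN(0)=0$.

To differentiate $\cN$ at a smooth $h$ in a direction $\dot h$, decompose $\dot h\nu=\omega\nu_h+Z$, where $\omega=(\nu\cdot\nu_h)\dot h$ and $Z$ is tangent to $\Sigma_h$. The variation of $u_h$ at a fixed point is $-P_h(\cN(h)\omega)$. The variation of $\nu_h$ does not contribute, because $\nabla u_h$ is parallel to $\nu_h$. The equation gives $\p_{\nu_h}^2u_h=1-H_h\cN(h)$ on $\Sigma_h$. Therefore
\begin{equation}\label{DN}
\cN'(h)\dot h=\Lambda_h\big(\cN(h)\omega\big)+\big(1-H_h\cN(h)\big)\omega+Z\cdot\nabla_{\Sigma_h}\cN(h).
\end{equation}
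In particular, $\cN'(0)\dot h=\dot h$. This operator does not map $H^{k-1/2}$ onto $H^{k-3/2}$, so we will linearize at an approximate solution instead.

\subsection{Positive Neumann data}

\begin{proof}[Proof of Theorem~\ref{main}]
For $c=0$, the theorem follows from Proposition~\ref{topology} and Section~\ref{sec:zero}. Let $c>0$ be small, and fix $k=N+3$. We solve $\cN(h)=c$.

The function $h_2=-\frac12\cN''(0)(1,1)$ is smooth, since it belongs to every Sobolev space. Put $h_c=c+c^2h_2$. By Taylor's formula,
\[
\cN(h_c)=c+O(c^3)
\]
in each Sobolev norm. Also $\nu\cdot\nu_{h_c}=1+O(c^2)$. Thus \eqref{DN} gives
\[
\cN'(h_c)=1+cA+O(c^2),\qquad A=\Lambda_0-H_0,
\]
in the norm of operators from $H^{k-1/2}(\Sigma)$ to $H^{k-3/2}(\Sigma)$.

The operator $\Lambda_0$ differs by a smoothing operator from the Dirichlet--Neumann operator of $L$ in $\Omega\cap B'$ with zero data on $\p B'$. Hence $A$ is a pseudodifferential operator of order one with principal symbol $|\xi|$. By G\aa rding's inequality, it is bounded below in the inner product of $H^{k-3/2}$. For small $c$ we deduce
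\[
\|g\|_{H^{k-3/2}}\le2\|(1+cA)g\|_{H^{k-3/2}}.
\]
Ellipticity then gives $c\|g\|_{H^{k-1/2}}\lesssim\|(1+cA)g\|_{H^{k-3/2}}$. Since $1+cA$ has index zero, it is invertible, with inverse of norm $O(1/c)$. The same is therefore true of $\cN'(h_c)$.

On the ball of radius $c^{3/2}$ in $H^{k-1/2}(\Sigma)$, consider the map
\[
g\longmapsto g-\cN'(h_c)^{-1}\big(\cN(h_c+g)-c\big).
\]
Its value at $0$ is $O(c^2)$, and its Lipschitz constant is $O(c^{1/2})$. It has a fixed point $g$. Then $h=h_c+g=O(c)$ solves $\cN(h)=c$.

We check that $u_h$ is positive. As $c\to0$, the functions $u_h\circ\Psi_h$ converge to $u_*$ in $C^2$ near $\Sigma$, and uniformly in $\Omega$ by \eqref{Xdecay}. The Hessian of $u_*$ on $\Sigma$ is $\nu\otimes\nu$. So the second derivative of $u_h$ along the normals to $\Sigma_h$ is at least $\frac12$ in a collar of fixed width. Since $u_h=0$ and $\p_{\nu_h}u_h=c$ on $\Sigma_h$, we get $u_h>0$ in this collar. Away from $\Sigma$, the function $u_*$ has a positive lower bound, because it tends to $1$ at infinity. Hence $u_h>0$ in all of $\Omega_h$.

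Thus $u_h$ solves \eqref{serrin} in $\Omega_h$, and \eqref{decay} follows from \eqref{Xdecay}. By (B), the boundary $\Sigma_h$ is real analytic. In particular $h$ is smooth, and $u_h$ is smooth up to the boundary. Finally, $\Psi_h$ is a diffeomorphism of $\R^N$ that maps $K$ onto $\R^N\setminus\Omega_h$. Together with Proposition~\ref{topology}, this proves the theorem.
\end{proof}

\end{document}
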